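# Semiconcave functions lift along noncollapsing sequences of Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nepechiy constructed, near each point $p$ of an Alexandrov space, a 2-convex function that agrees with $\operatorname{dist}_p^2$ to second order and lifts to nearby spaces of the same dimension. We extend both assertions. *Every* $\lambda$-concave function lifts, with the same constant if $\lambda\ne0$. *Every* 2-homogeneous $\lambda$-concave function on a tangent cone is the second-order expansion of a $\lambda$-concave function. This settles Petrunin's lifting problem for functions and its local form for convex hypersurfaces. It follows that convex hypersurfaces in smoothable Alexandrov spaces inherit the lower curvature bound.

## 1. Introduction

### Conventions

Alexandrov spaces are complete and finite-dimensional, with curvature bounded below. We write $d_x(y)=|xy|$.

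A function $f$ on an open set is *$\lambda$-concave* if it is locally Lipschitz and $f(\gamma(t))-\lambda t^2/2$ is concave along every unit-speed shortest path $\gamma$ in its domain. If the space has boundary, this is required of the pullback of $f$ to the double, as in [N, P2]. The property is local and is preserved by finite minima. A function $F$ is *$\lambda$-convex* if $-F$ is $(-\lambda)$-concave.

A *noncollapsing sequence* $X_i\to X$ is a pointed Gromov–Hausdorff convergent sequence in which all the spaces, including $X$, have the same dimension $n$ and a common lower curvature bound. We realize it as local Hausdorff convergence inside a proper metric space $Z$, and we fix a nearest-point map $\theta:Z\to X$.

For open $U\subset X$, write $W\prec U$ if $W\subset Z$ is bounded and open and $\overline W\cap X\subset U$. Every compact subset of $U$ lies in such a $W$. For functions $f_i:W\cap X_i\to\mathbb R$, defined for large $i$, we write $f_i\to f$ if
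$$\sup_{W\cap X_i}|f_i-f\circ\theta|\to0 .$$

### Previous results

Perelman [Per] constructed strictly concave functions near any point, and these lift along noncollapsing sequences. Kapovitch [K1] arranged a strict maximum at a prescribed point. See also [P2, §7].

The strongest result I know is Nepechiy's [N, Theorem A]. Near every $p$ there is a 2-convex function $F=d_p^2+o(d_p^2)$. His construction has $(2-\varepsilon)$-convex lifts, which are comparable to $d_{p_i}^2$ outside small balls.

These results lift specially constructed functions. Petrunin [P2, §9.1] asked whether arbitrary $\lambda$-concave functions and convex hypersurfaces lift. The hypersurface form is quoted as open in [N]. I know of no later solution and no later strengthening of Nepechiy's theorem, although I could not search the literature.

### New results

**Theorem 1 (lifting).** *Let $X_i\to X$ be noncollapsing, let $f$ be $\lambda$-concave on an open set $U\subset X$, and let $W\prec U$.*

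*(a) There are $\lambda_i$-concave functions $f_i:W\cap X_i\to\mathbb R$ with $f_i\to f$ and $\lambda_i\to\lambda$.*

*(b) If $\lambda\neq0$, one can take $\lambda_i=\lambda$. The same holds for $\lambda=0$ if $U$ carries a $(-1)$-concave function, as does a small neighborhood of any point.*

*(c) If $f$ is locally $L$-Lipschitz, the $f_i$ in (a) and (b) can be taken locally $L_i$-Lipschitz with $L_i\to L$.*

Section 8 shows that noncollapsing is necessary for every $\lambda$, and that the extra hypothesis for $\lambda=0$ cannot be dropped.

Let $\log_px\in T_pX$ be the vector of length $|px|$ tangent to a chosen shortest path from $p$ to $x$. Different choices differ by $o(|px|)$.

**Theorem 2 (prescribed second-order expansion).** *Let $X$ be an Alexandrov space and $p\in X$. Let $h:T_pX\to\mathbb R$ be $\lambda$-concave, with $h(tv)=t^2h(v)$ for $t\ge0$. Then there is a $\lambda$-concave function $f$ near $p$ with*
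$$f(x)=h(\log_px)+o(|px|^2).$$

Nepechiy's existence statement is the case $h(v)=-|v|^2$. In that case the lifts can be made to satisfy the full conclusion themselves, on balls of a fixed radius.

**Corollary 3.** *For every $p\in X$ there are $r>0$ and a 2-convex function $F=d_p^2+o(d_p^2)$ on $B(p,3r)$ with the following property. For every noncollapsing sequence $X_i\to X$, there are points $p_i\to p$ and 2-convex functions $F_i$ on $B(p_i,r)\subset X_i$ such that $F_i\to F$ uniformly and, for each large $i$,*
$$\lim_{x\to p_i}F_i(x)/|p_ix|^2=1 .$$

Call a closed set *convex* if any two of its points are joined within it by some shortest path of the ambient space. A *convex body* is a compact convex proper subset with nonempty interior.

**Corollary 4.** *Let $X_i\to X$ be a noncollapsing sequence of spaces without boundary. Every point of $X$ has a neighborhood $U$ such that, for every convex body $K\subset U$, there are convex bodies $K_i\subset X_i$ with $K_i\to K$ and $\partial K_i\to\partial K$. If $X$ has a positive lower curvature bound, one can take $U=X$.*

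**Corollary 5.** *Let $X$ be a noncollapsed limit of complete Riemannian $n$-manifolds without boundary with $\sec\ge\kappa$, where $n\ge3$. Let $K\subsetneq X$ be closed and convex with nonempty interior. Then every component of $\partial K$, with its induced length metric, has curvature $\ge\kappa$.*

In particular, the boundary conjecture holds for every Alexandrov space whose double is such a limit. Petrunin [P2, §9.1] pointed out that lifting would give the smoothable case. I make no claim about the general conjecture.

### Method and credit

The new ingredient is Proposition 5.3. It shows that at every point $q$, the inf-convolution of a $\lambda$-concave function is touched from above by a function
$$\text{const}+\frac1{2s}d_z^2-\frac a2d_q^2,\qquad \frac1s-a=\lambda+O(s).$$
The negative term is centered exactly at the contact point. This reduces the general problem to an infinitesimal lifting of $-d_q^2$.

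Sections 3 and 4 prove that infinitesimal statement in full, so no result of [N] is assumed. They follow Nepechiy's ideas: gluing by minima, induction on the Euclidean factor, and a conical perturbation. They also use the Perelman–Kapovitch packing argument. Gluing across scales, used in Section 6, is again an idea of [N].

The use of quasigeodesics in Section 5 is modeled on the proof of [P2, Theorem 3.3.1]. Inf-convolutions on Alexandrov spaces appear in [P3, ZZ].

## 2. Standard facts

We use basic Alexandrov geometry [BGP, BBI], including the first variation formula and the splitting, doubling and globalization theorems.

On a Euclidean cone with vertex $o$, put $|v|=|ov|$ and
$$\langle u,v\rangle=\tfrac12(|u|^2+|v|^2-|uv|^2).$$
For a unit vector $\xi$, the Busemann function of the ray through $\xi$ is $b_\xi=-\langle\xi,\cdot\rangle$. It is concave if the cone has curvature $\geq0$.

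**(F1)** In curvature $\ge-k^2$, the function $d_z$ is $(k+1/R)$-concave on $\{d_z>R\}$. In curvature $\ge-1$, the function $d_z^2/2$ is $(1+R^2)$-concave on $B(z,R)$.

**(F2)** A $\lambda$-concave function has a differential $D_zf:T_zX\to\mathbb R$ at every point of its domain. The differential is Lipschitz, concave and positively 1-homogeneous [P2, §1].

**(F3)** If $\dim X=n$ and $v\in\Sigma_xX$, there is a noncontracting map $\Sigma_xX\to S^{n-1}$ that preserves distances to $v$ [BBI, Proposition 10.6.10].

**(F4)** (Quasigeodesics; [PP2], [P2, §5 and Appendix].) Let $X$ have curvature $\ge-1$ and no boundary. For every $z\in X$ and $\xi\in\Sigma_z$ there is a 1-Lipschitz curve $\gamma:[0,\infty)\to X$ with $\gamma(0)=z$ and the following two properties.

* If $f$ is $\lambda$-concave on an open set containing $\gamma([0,t])$, then
$$f(\gamma(t))\le f(z)+tD_zf(\xi)+\lambda t^2/2 .$$
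* If a shortest path from $z$ to $x$ makes angle $\alpha$ with $\xi$, then $|x\gamma(t)|$ is at most the third side of the hinge in $\mathbb H^2$ with sides $|zx|$, $t$ and angle $\alpha$.

The second property is the integrated form of $(\cosh d_x\circ\gamma)''\le\cosh d_x\circ\gamma$.

**(F5)** In a noncollapsing sequence, $\partial X_i\to\partial X$. If $\partial X=\emptyset$, this means that $\partial X_i$ eventually misses each bounded set. This follows from Perelman's stability theorem [K2].

## 3. Liftable functions and gluing

Until the last paragraph of Section 5, all spaces have no boundary and, after scaling, have curvature $\ge-1$. Fix a noncollapsing sequence $X_i\to X$. Balls in $Z$ are denoted by $\mathbf B(q,r)$.

Let $W\prec U$. Since $Z$ is proper, every neighborhood of $\overline W\cap X$ in $Z$ contains $W\cap X_i$ for large $i$. In particular, $\theta(W\cap X_i)$ eventually lies in a fixed compact subset of $U$.

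Let $\mathcal L_\lambda(U)$ be the set of continuous functions on $U$ that satisfy the conclusion of Theorem 1(a) for every $W\prec U$. By a diagonal argument, membership follows once we find, for each $W\prec U$, each $\varepsilon>0$ and all large $i$, a $(\lambda+\varepsilon)$-concave function on $W\cap X_i$ within $\varepsilon$ of $f\circ\theta$.

The following rules are immediate.

* Constants lie in $\mathcal L_0$, and $\mathcal L_\lambda\subset\mathcal L_\mu$ for $\lambda\le\mu$.
* $\mathcal L_\lambda$ is closed under finite minima, and $a\mathcal L_\lambda+b\mathcal L_\mu\subset\mathcal L_{a\lambda+b\mu}$ for $a,b\ge0$.
* If $f^j\in\mathcal L_{\lambda_j}(U)$, $\lambda_j\to\lambda$ and $f^j\to f$ locally uniformly, then $f\in\mathcal L_\lambda(U)$.
* $d_z^2/2\in\mathcal L_{1+R^2}(B(z,R))$, by (F1) applied to points $z_i\to z$.

Call $q\in X$ **good** if for every $\delta>0$ there are arbitrarily small $r>0$ with the following property. For all large $i$ there is a $(-1+\delta)$-concave function $h_i$ on $\mathbf B(q,2r)\cap X_i$ with
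$$|h_i+\tfrac12d_q^2|\le\delta r^2. \tag{1}$$

**Lemma 3.1 (gluing).** *Let $f:U\to\mathbb R$ be continuous. Suppose that for each $q\in U$ there are an open neighborhood $V\subset U$, a number $a\ge0$ and a function $g\in\mathcal L_{\lambda+a}(V)$ such that*
$$f\le g-\tfrac a2d_q^2\ \text{ on }V,\qquad f(q)=g(q),$$
*and such that either $a=0$ or $q$ is good. Then $f\in\mathcal L_\lambda(U)$.*

*Proof.* Fix $W\prec U$ and $\varepsilon>0$. For $q\in\overline W\cap X$, take $V,a,g$ as in the hypothesis, and choose $\delta>0$ with $a\delta\le\varepsilon/10$. Choose $r=r_q<1/3$ such that $\mathbf B(q,2r)\prec V$ and, if $a>0$, functions $h_i$ as in (1) exist. If $a=0$, put $h_i=0$.

Let $g_i\to g$ be lifts on $\mathbf B(q,2r)$, and let $q_i\in X_i$ converge to $q$. Define
$$G_{q,i}=g_i+ah_i+\varepsilon\left(d_{q_i}^2-r^2/2\right)\quad\text{on }\mathbf B(q,2r)\cap X_i .$$
For large $i$ this function is $(\lambda+6\varepsilon)$-concave.

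The function $E=g-\frac a2d_q^2-f$ is continuous and nonnegative on $V$, and $E(q)=0$. For large $i$,
$$\left|G_{q,i}-f\circ\theta-E\circ\theta-\varepsilon(d_q^2-r^2/2)\right|\le\varepsilon r^2/5 .$$
Choose $\rho_q\in(0,r)$, independent of $i$, such that $E\circ\theta+\varepsilon d_q^2<\varepsilon r^2/5$ on $\mathbf B(q,\rho_q)$. Then on the domain of $G_{q,i}$:

1. $G_{q,i}\ge f\circ\theta-\varepsilon$ everywhere;
2. $G_{q,i}>f\circ\theta$ where $d_q\ge r_q$;
3. $G_{q,i}<f\circ\theta$ where $d_q<\rho_q$.

Choose a finite set $Q$ such that the balls $\mathbf B(q,\rho_q)$, $q\in Q$, cover $\overline W\cap X$. For large $i$ they cover $W\cap X_i$. On that set define
$$f_i(x)=\min\{G_{q,i}(x):q\in Q,\ |qx|<2r_q\}.$$
By 1 and 3, $f\circ\theta-\varepsilon\le f_i<f\circ\theta$. By 2, an index $q$ with $|qx|\ge r_q$ never attains the minimum. So near any point $x_0$, the function $f_i$ is the minimum of the fixed finite family $\{G_{q,i}:|qx_0|\le r_q\}$. Hence $f_i$ is $(\lambda+6\varepsilon)$-concave. ∎

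## 4. Every point is good

Say that an $n$-dimensional Euclidean cone $C$ of curvature $\geq0$ has **property (P)** if
$$-\tfrac12|\cdot|^2\in\mathcal L_{-1}(C)$$
for every noncollapsing sequence $X_i\to C$ with lower curvature bounds $\kappa_i\to0$.

**Lemma 4.1.** *If $T_qX$ has property (P), then $q$ is good for every noncollapsing sequence $X_i\to X$.*

*Proof.* Otherwise there is $\delta>0$ such that, for every small $r$, the required $h_i$ fails to exist for infinitely many $i$. Take $r_j\to0$ and $q_i\to q$ with $q_i\in X_i$. Choose indices $i_j$ at which failure occurs for $r_j$, so large that
$$|qq_{i_j}|=o(r_j),\qquad (r_j^{-1}X_{i_j},q_{i_j})\to(T_qX,o).$$
The lower curvature bounds of the rescaled spaces tend to $0$. Property (P) gives $(-1+o(1))$-concave functions on their balls of radius $3$, within $o(1)$ of $-\frac12d_{q_{i_j}}^2$. Multiplying by $r_j^2$ and returning to the original metric gives the required $h_{i_j}$ for large $j$. This is a contradiction. ∎

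**Proposition 4.2.** *Every such cone has property (P). Consequently, every point is good for every noncollapsing sequence.*

*Proof.* We use downward induction on $k=n,\dots,0$ to prove (P) for all cones $C=\mathbb R^k\times C'$. Here $C'$ is a cone of dimension $m=n-k$, with unit sphere $\Sigma'$. For $m=0$ it is a point. Write points of $C$ as $x=(u,y)$, and fix $X_i\to C$ with $\kappa_i\to0$.

**Step 1: Busemann functions.** Let $S\subset C$ be a finite set of unit vectors. Choose $R_i\to\infty$ so slowly that $\kappa_iR_i^2\to0$ and that, for each $\xi\in S$, there are points $\xi_i\in X_i$ at distance $o(1)$ from $R_i\xi$. Put
$$b_{\xi,i}=d_{\xi_i}-R_i .$$
On bounded sets these functions converge to $b_\xi$, and they are $o(1)$-concave by (F1). So $b_\xi\in\mathcal L_0(C)$.

It follows that $-\langle q,\cdot\rangle\in\mathcal L_0(C)$ for all $q\in C$. Also $-|y|\in\mathcal L_0(C)$: for $m\geq1$ it equals $\min_{\xi\in\Sigma'}b_\xi$, a locally uniform limit of finite minima.

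For a bounded sequence $x_i\in X_i$ and $\xi,\eta\in S$, the comparison angle of the triangle $\xi_ix_i\eta_i$ at $x_i$ tends to $\angle(\xi,\eta)$. Thus, for any choice of directions $\uparrow$ of shortest paths,
$$\liminf_i\angle(\uparrow_{x_i}^{\xi_i},\uparrow_{x_i}^{\eta_i})\ge\angle(\xi,\eta). \tag{2}$$

**Step 2: the choice of $S$.** There is a finite set $\Xi\subset\Sigma'$ whose image under every noncontracting map $\Xi\to S^{m-1}$ spans $\mathbb R^m$. For $m=0$ take the empty set, and for $m=1$ take one point. For $m\ge2$, the space $\Sigma'$ has $t$-separated subsets with at least $\mathrm{const}\cdot t^{-(m-1)}$ points, while those of $S^{m-2}$ have $O(t^{-(m-2)})$ points. So such a subset works when $t$ is small.

By compactness there is $M>0$ such that
$$M\sum_{\xi\in\Xi}\langle\bar\xi,w\rangle^2\ge|w|^2$$
for every such map $\xi\mapsto\bar\xi$ and every $w\in\mathbb R^m$.

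Let $S=\{\pm e_1,\dots,\pm e_k\}\cup\Xi$, where $(e_j)$ is the standard basis of $\mathbb R^k$. Assign weights $\mu_{\pm e_j}=1/2$ and $\mu_\xi=M$ for $\xi\in\Xi$.

A noncontracting map $S\to S^{n-1}$ sends each pair $\pm e_j$ to an antipodal pair. A point at distance $\ge\pi/2$ from both points of an antipodal pair is orthogonal to them. So the $\bar e_j$ are orthonormal, and the image of $\Xi$ lies in their orthogonal complement. Therefore
$$\sum_{\xi\in S}\mu_\xi\langle\bar\xi,w\rangle^2\ge1\qquad\text{for all }w\in S^{n-1}. \tag{3}$$

We deduce that
$$\sum_{\xi\in S}\mu_\xi\cos^2\angle(v,\uparrow_x^{\xi_i})\ge1-o(1), \tag{4}$$
uniformly over $x\in X_i$ in a bounded set, $v\in\Sigma_x$, and all choices of shortest paths. Indeed, suppose a sequence $(x_i,v_i)$ violates (4) by a fixed amount. Apply (F3) at $v_i$, and pass to a subsequence along which the images of $v_i$ and of the $\uparrow_{x_i}^{\xi_i}$ converge. By (2) the limits define a noncontracting map $S\to S^{n-1}$, and this contradicts (3).

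**Step 3: a liftable function near $q=(u_0,o)$.** For $\tau>0$ put $\varphi(t)=\tau t-t^2/2$ and
$$g^0=\sum_{\xi\in S}\mu_\xi\,\varphi\big(b_\xi-b_\xi(q)\big).$$
We claim that $g^0\in\mathcal L_{-1}(B(q,\tau))$.

Let $W\prec B(q,\tau)$, and put $g_i^0=\sum_\xi\mu_\xi\varphi(b_{\xi,i}-b_\xi(q))$. Then $g_i^0\to g^0$. Along a unit-speed shortest path $\gamma$ in $W\cap X_i$, let $\beta=b_{\xi,i}\circ\gamma-b_\xi(q)$. For large $i$ we have $|\beta|<\tau$ and $\beta''\le\delta_i$, where $0\le\delta_i\to0$ independently of $\gamma$. In the sense of distributions,
$$(\varphi\circ\beta)''=(\tau-\beta)\beta''-(\beta')^2\le2\tau\delta_i-(\beta')^2 .$$
Sum over $\xi$ with the weights $\mu_\xi$. The first variation formula and (4) show that $g_i^0$ is $(-1+o(1))$-concave. This proves the claim.

The terms of $g^0$ indexed by $\pm e_j$ add up to $-|u-u_0|^2/2$. For $\xi\in\Xi$ we have $b_\xi(q)=0$ and $|b_\xi|\le|y|$. Hence on $B(q,\tau)$,
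$$g^0(u,y)\ge-\tfrac12|u-u_0|^2-2\tau M\,\#\Xi\,|y|,\qquad g^0(q)=0. \tag{5}$$

**Step 4: gluing.** For $c>0$ let $f_c(x)=-\frac12|x|^2-c|y|$. We check the hypothesis of Lemma 3.1 with $\lambda=-1$ at each $q\in C$.

If $q=(u_0,o)$, choose $\tau$ with $2\tau M\,\#\Xi\le c$. Take $a=0$ and
$$g=g^0+\tfrac12|q|^2-\langle q,\cdot\rangle\in\mathcal L_{-1}(B(q,\tau)).$$
By (5), $g\ge-\frac12|u|^2-c|y|\ge f_c$, with equality at $q$. When $k=n$, this case covers all points.

Otherwise $q=(u_0,y_0)$ with $y_0\ne o$, and $T_qC$ splits off $\mathbb R^{k+1}$. By the induction hypothesis and Lemma 4.1, $q$ is good. We have the identity
$$f_c=\left[\tfrac12|q|^2-\langle q,\cdot\rangle-c|y|\right]-\tfrac12d_q^2 .$$
The bracket lies in $\mathcal L_0(C)$ by Step 1, so we take it as $g$, with $a=1$.

Thus $f_c\in\mathcal L_{-1}(C)$. Letting $c\to0$ gives (P). ∎

## 5. The support inequality and the proof of Theorem 1

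**Lemma 5.1.** *For $u,v\in T_o\mathbb H^2$ with $|u|,|v|\le1$,*
$$\operatorname{dist}(\exp u,\exp v)^2\le|u-v|^2+|u\wedge v|^2 .$$

*Proof.* If $u\wedge v=0$, equality holds. Otherwise write the segment $(1-t)u+tv$, $t\in[0,1]$, in polar coordinates $(r,\phi)$. Then $r\le1$ and $r^2|\dot\phi|=|u\wedge v|$. Its image under $\exp$ has squared speed
$$\dot r^2+\sinh^2r\,\dot\phi^2=|u-v|^2+\frac{\sinh^2r-r^2}{r^4}\,|u\wedge v|^2 .$$
By its power series, the fraction is at most $\sinh^2(1)-1<1$. ∎

**Lemma 5.2.** *Let $C$ be a Euclidean cone of curvature $\ge0$ without boundary.*

*(a) A concave, positively 1-homogeneous function $H\ge0$ on $C$ vanishes identically.*

*(b) If $|e|=1$ and $\langle e,\cdot\rangle$ is concave, then $C=\mathbb R\times C'$ with $e=(1,o)$.*

*Proof.* Let $H$ be concave and 1-homogeneous, and let $|\xi|=1$. Apply (F4) at the point $\xi$, in the direction of the vertex. The derivative of $H$ in that direction is $-H(\xi)$. So $\eta=\gamma(2)$ satisfies
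$$H(\eta)\le-H(\xi),\qquad|\xi\eta|\le2 .$$
This proves (a).

For (b), take $H=\langle e,\cdot\rangle$ and $\xi=e$. Then $\langle e,\eta\rangle\le-1$ and $4\ge|e\eta|^2\ge3+|\eta|^2$. Hence $\eta$ is a unit vector at angle $\pi$ from $e$, and the splitting theorem applies. ∎

**Proposition 5.3 (support inequality).** *Let $0<\delta\le1/3$, and let $f$ be $\lambda$-concave on $B(z,3\delta)$. Let $q\in X$ and $s>0$ satisfy $\ell:=|qz|<\delta$ and $\ell^2+\lambda s\le1$. Suppose $f+d_q^2/(2s)$ has a local minimum at $z$.*

*Then for every $x\in B(q,\delta)$ there is $y\in B(z,3\delta)$ such that*
$$f(y)+\frac{|xy|^2}{2s}\le f(z)+\frac{|xz|^2}{2s}-\frac a2|xq|^2,\qquad\text{where }a=\frac{1-\ell^2-\lambda s}{s(1+\ell^2)}. \tag{6}$$

*Proof.* Suppose first that $\ell=0$. Then $D_zf\ge0$, so $D_zf=0$ by Lemma 5.2(a). Hence $f(x)\le f(z)+\lambda|xz|^2/2$, which is (6) with $y=x$.

Now let $\ell>0$, and let $e$ be the direction of a shortest path from $z$ to $q$. Minimality and the first variation formula give
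$$D_zf+\frac\ell s\,b_e\ge0\quad\text{on }T_zX .$$
The left side is concave and 1-homogeneous, so it vanishes by Lemma 5.2(a). In particular $\langle e,\cdot\rangle=\frac s\ell D_zf$ is concave. By Lemma 5.2(b),
$$T_zX=\mathbb R\times C',\qquad\log_zq=(\ell,o),\qquad D_zf(t,w)=\frac{\ell t}{s}.$$

Write $\log_zx=(t,w)$, and put $v=(t-\ell,w)$. Then $|v|\le|zx|+\ell<3\delta$ and
$$|xz|^2=|v|^2+2\ell(t-\ell)+\ell^2. \tag{7}$$
Let $y=\gamma(|v|)$, where $\gamma$ is given by (F4) at $z$ in the direction of $v$. If $v=o$, put $y=z$. Then $y\in B(z,3\delta)$ and
$$f(y)\le f(z)+\frac{\ell(t-\ell)}s+\frac\lambda2|v|^2. \tag{8}$$

The vectors $\log_zx$, $\log_zq$ and $v$ lie in the flat half-plane $\mathbb R\times\mathbb R_{\ge0}w$, which is a line if $w=o$. All three have norm at most $1$. Computing in this half-plane,
$$|\log_zx-v|=\ell,\qquad|\log_zx-\log_zq|=|v|,$$
$$|\log_zx\wedge v|=|\log_zx\wedge\log_zq|=\ell|w|\le\ell|v| .$$
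Apply the hinge comparison of (F4) to the pair $(\log_zx,v)$, and the ordinary hinge comparison to $(\log_zx,\log_zq)$. With Lemma 5.1 these give
$$|xy|^2\le\ell^2+\ell^2|v|^2,\qquad|xq|^2\le(1+\ell^2)|v|^2. \tag{9}$$

From (7), (8) and the first inequality of (9),
$$f(y)+\frac{|xy|^2}{2s}\le f(z)+\frac{|xz|^2}{2s}-\frac{1-\ell^2-\lambda s}{2s}\,|v|^2 .$$
Since $1-\ell^2-\lambda s\ge0$, the second inequality of (9) gives (6). ∎

### Proof of Theorem 1

**(a)** Choose an open set $V\subset X$ containing $\overline W\cap X$, with compact closure in $U$. Choose $\delta\in(0,1/3]$ so that the closed $4\delta$-neighborhood $N\subset X$ of $\overline V$ lies in $U$. Let $\Lambda\ge1$ be a Lipschitz constant of $f$ on the compact set $N$. For $s>0$ define
$$f^s(x)=\min_{y\in N}\left(f(y)+\frac{|xy|^2}{2s}\right),\qquad x\in V .$$
This function is continuous and satisfies $f-\Lambda^2s/2\le f^s\le f$. Every minimizer lies within $2\Lambda s$ of $x$.

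Let $q\in V$, and let $z$ be a minimizer for $q$, so that $\ell=|qz|\le2\Lambda s$. For all small $s$, independently of $q$, Proposition 5.3 applies and $B(z,3\delta)\subset N$. With $g=f(z)+d_z^2/(2s)$, it gives
$$f^s\le g-\tfrac a2d_q^2\ \text{ near }q,\qquad f^s(q)=g(q).$$

On the neighborhood $B(z,3\Lambda s)$ of $q$ we have $g\in\mathcal L_{1/s+9\Lambda^2s}$. Since $\ell\le2\Lambda s$, we also have $a=1/s-\lambda+O(s)$, uniformly in $q$. So there is a constant $c=c(\Lambda,\lambda)$ such that $g\in\mathcal L_{\lambda+cs+a}$ near $q$.

Every point is good by Proposition 4.2. Lemma 3.1 therefore gives $f^s\in\mathcal L_{\lambda+cs}(V)$. Letting $s\to0$ gives $f\in\mathcal L_\lambda(V)$. Since $W\prec V$, this proves (a).

**(c)** Choose $t_0>0$ so that the $t_0$-neighborhood $W'$ of $W$ satisfies $W'\prec U$, and construct the $f_i$ on $W'$. Fix a small $t\in(0,t_0)$. For $x\in W\cap X_i$ and $\xi\in\Sigma_x$, (F4) and the convergence $f_i\to f$ give
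$$D_xf_i(\xi)\ge\frac{f_i(\gamma(t))-f_i(x)}t-\frac{\lambda_it}2\ge-L-\frac{|\lambda|t}2-o(1),$$
uniformly in $x$ and $\xi$. As $t$ is arbitrarily small, there are $L_i\to L$ with $D_xf_i(\xi)\ge-L_i$ for all such $x,\xi$. Applying this in both directions along shortest paths shows that $f_i$ is locally $L_i$-Lipschitz on $W\cap X_i$.

**(b)** If $\lambda\ne0$, replace $f_i$ by $(\lambda/\lambda_i)f_i$. If $\lambda=0$ and $\phi$ is $(-1)$-concave on $U$, take $(-1)$-concave lifts $\phi_i\to\phi$ and replace $f_i$ by $f_i+|\lambda_i|\phi_i$. By (c), applied on a relatively compact subset of $U$, the $\phi_i$ can be taken uniformly locally Lipschitz. So both modifications preserve (c).

**Spaces with boundary.** We use (F5). If $\partial X=\emptyset$, replace each $X_i$ that has boundary by its double. For large $i$ this changes nothing in a given bounded region.

If $\partial X\ne\emptyset$, recall that the distance between points $x,y$ in opposite halves of the double is $\min_{b\in\partial X}(|xb|+|by|)$. So the doubles converge, compatibly with their reflections $\sigma_i$. Lift the pullback of $f$ to functions $\tilde f_i$ defined on the preimages of $W\cap X_i$. Then $\min(\tilde f_i,\tilde f_i\circ\sigma_i)$ descends to $X_i$ and has all the required properties. ∎

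## 6. Second-order expansions

### Proof of Theorem 2

By doubling and symmetrizing as above, we may assume $\partial X=\emptyset$.

Choose a smooth function $\psi:[0,\infty)\to[-1,1]$ equal to $-1$ on $[1,2]$ and to $1$ outside $(1/2,4)$. Along unit-speed shortest paths in a cone, $|v|^2$ has second derivative $2$. Hence $\psi(|v|)$ has uniformly bounded second derivative along them. So for some $M$, the function
$$\Psi(v)=\psi(|v|)-M|v|^2$$
is $(-1)$-concave on $T_pX$.

Put $r_j=2^{-j}$. The maps $r_j^{-1}\log_p$ are Gromov–Hausdorff approximations for the noncollapsing sequence $(r_j^{-1}X,p)\to(T_pX,o)$, and we realize the convergence accordingly. Apply Theorem 1 to $h$ and $\Psi$, and scale back. For large $j$ we obtain locally $O(r_j)$-Lipschitz functions $h_j,\Psi_j$ on $B(p,8r_j)$, and numbers $0<\delta_j\to0$, such that:

* $h_j$ is $(\lambda+\delta_j)$-concave and $|h_j-h\circ\log_p|\le\delta_jr_j^2$;
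* $\Psi_j$ is $(-1)$-concave and $|\Psi_j-r_j^2\psi(d_p/r_j)+Md_p^2|\le\delta_jr_j^2$.

Set $\delta_j=1$ for the remaining indices, and define
$$\eta_j=\frac1j\sum_{k=1}^j\ \sup_{l\ge k}\sqrt{\delta_l}.$$
Then $\eta_j\to0$, $\eta_j\ge\sqrt{\delta_j}$ and $\frac j{j+1}\le\eta_{j+1}/\eta_j\le1$. In particular $G_j=h_j+\eta_j\Psi_j$ is $\lambda$-concave for large $j$.

Put $f(p)=0$, and for $x\ne p$ near $p$ put
$$f(x)=\min\{G_j(x):r_j/4<|px|<8r_j\}.$$
Let $m=m(x)$ satisfy $r_m\le|px|<2r_m$. Every index $j$ in the minimum has $|j-m|\le2$. For these indices, uniformly as $x\to p$,
$$G_j(x)=h(\log_px)-\eta_mM|px|^2+\eta_m\left(r_j^2\psi(|px|/r_j)+o(r_m^2)\right). \tag{10}$$
This gives the asserted expansion of $f$.

Since $\psi(|px|/r_m)=-1$, formula (10) also shows that, close to $p$, we have $G_j(x)>G_m(x)$ whenever $|px|/r_j\notin(1/2,4)$. So near each $x_0\ne p$, the function $f$ is the minimum of the fixed finite family $\{G_j:|px_0|/r_j\in[1/2,4]\}$. Thus $f$ is $\lambda$-concave and uniformly locally Lipschitz on a punctured neighborhood of $p$. It is continuous at $p$, hence Lipschitz near $p$.

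Finally, consider a shortest path through $p$. The restriction of $f$ is $\lambda$-concave on each side of $p$. Both one-sided derivatives at $p$ vanish, because $f=O(d_p^2)$. So $f$ is $\lambda$-concave on the whole path. ∎

### Proof of Corollary 3

Let $f=-F$ be given on $B(p,3r)$ by Theorem 2 with $h=-|v|^2$. Since $D_pf=0$, we have $f\le-d_p^2$.

Take $(-2)$-concave lifts $f_i\to f$ on $\mathbf B(p,5r/2)$. Let $p_i$ maximize $f_i$ on $X_i\cap\overline{\mathbf B}(p,2r)$. Then $p_i\to p$ and $f_i(p_i)\to0$. By $(-2)$-concavity,
$$f_i-f_i(p_i)\le-d_{p_i}^2\quad\text{on }B(p_i,r).$$

Theorem 2, applied in $X_i$, gives a $(-2)$-concave function $g_i=-d_{p_i}^2+o(d_{p_i}^2)$ near $p_i$. Choose $\rho_i\to0$ so that $g_i$ is defined on $B(p_i,2\rho_i)$ and satisfies $|g_i+d_{p_i}^2|\le d_{p_i}^2/(2i)$ there. The function
$$u_i=\left(1+\frac1i\right)\big(f_i-f_i(p_i)\big)+\frac{\rho_i^2}{4i}$$
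is $(-2)$-concave. It satisfies $u_i>g_i$ near $p_i$, and $u_i<g_i$ where $\rho_i\le d_{p_i}<2\rho_i$.

Define $-F_i=\min(u_i,g_i)$ on $B(p_i,2\rho_i)$, and $-F_i=u_i$ on the rest of $B(p_i,r)$. Then $F_i$ is 2-convex, equals $-g_i$ near $p_i$, and converges uniformly to $F$. ∎

## 7. Convex hypersurfaces

Let $\partial X=\emptyset$, and let $K\subsetneq X$ be closed and convex with nonempty interior. Then $K$ is an $n$-dimensional Alexandrov space with the same curvature bound as $X$. We recall three known facts.

**(i)** *The Alexandrov boundary of $K$ is its topological boundary. In particular, $\operatorname{int}K$ is dense in $K$.*

Interior points are clearly not Alexandrov boundary points. Suppose some topological boundary point lies outside the Alexandrov boundary, which is closed. Then some $x\notin K$ has a nearest point $z\in K$ for which $T_zK$ has no boundary. For $e=\uparrow_z^x$, the function $b_e$ is concave and nonnegative on $T_zK$, so it vanishes there by Lemma 5.2(a). By (F3), $\Sigma_zK$ then has a noncontracting map to $S^{n-2}$. This contradicts $\dim\Sigma_zK=n-1$.

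**(ii)** *Every shortest path of $X$ with endpoints in $\operatorname{int}K$ lies in $\operatorname{int}K$.*

After deleting a short initial arc, the path is the unique shortest path between its ends, so it lies in $K$. In any Alexandrov space, a shortest path between non-boundary points avoids the boundary.

**(iii)** (Perelman; see [P2, Theorem 3.3.1].) *On $\operatorname{int}K$, in curvature $\ge-1$, the function $u=\sinh\operatorname{dist}_{\partial K}$ satisfies $u''\le u$ along shortest paths. In curvature $\ge1$, the function $u=\sin\operatorname{dist}_{\partial K}$ is positive and satisfies $u''\le-u$.*

**Lemma 7.1.** *Let $\Omega\subset X$ be open and contain every shortest path with endpoints in it. Let $f$ be $\lambda$-concave on $\Omega$ with $\lambda<0$. Suppose $D=\{f\ge c\}\neq X$ is compact and $\max f>c$. Then $D$ is the Hausdorff limit of convex bodies $D_i\subset X_i$ that are superlevel sets of $\lambda$-concave functions.*

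*Proof.* Choose $W$ with $D\subset W\prec\Omega$. Take $\lambda$-concave lifts $f_i$, and put $D_i=\{x\in W\cap X_i:f_i(x)\ge c\}$.

All limit points of sequences $x_i\in D_i$ lie in $D$, so $D_i$ is compact for large $i$. By concavity, $\{f>c\}$ is dense in $D$. Hence $D_i\to D$, and for large $i$ the set $D_i$ is a proper subset with nonempty interior.

Shortest paths with endpoints in $D_i$ subconverge to shortest paths with endpoints in $D$, and these lie in $D$. So for large $i$ all the former lie in $W$. By concavity of $f_i$, they lie in $D_i$. ∎

### Proof of Corollary 4

Scale so that $X$ has curvature $\ge-1$. By Theorem 2, the given point has a neighborhood $U$ carrying a $(-2)$-concave function $\phi$ with $|\phi|<1/4$.

Let $K\subset U$ be a convex body, and let $u=\sinh\operatorname{dist}_{\partial K}$ on $\Omega=\operatorname{int}K$. Fix $s>0$. By (iii), $\min(u/s,1)$ is $(s'/s)$-concave on $\{u<s'\}$ for every $s'>s$. It is constant on $\{u>s\}$. Hence it is 1-concave on $\Omega$, and
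$$f=\min(u/s,1)+\phi$$
is $(-1)$-concave. Moreover,
$$\{u\ge s\}\subset\{f>1/2\}\subset\{f\ge1/2\}\subset\{u\ge s/4\}.$$
By (ii), Lemma 7.1 applies to $\{f\ge1/2\}$ for small $s$. By (i), these sets converge to $K$ as $s\to0$. A diagonal argument gives convex bodies $K_i\to K$. Then $\partial K_i\to\partial K$ by (i) and (F5).

If $X$ has a positive lower curvature bound, scale it to $1$, and let $K$ be any convex body. Apply Lemma 7.1 to $u=\sin\operatorname{dist}_{\partial K}$ on $\Omega=\{u>s/2\}$ with $c=s$, and conclude in the same way. ∎

### Proof of Corollary 5

We use two published theorems.

* A convex hypersurface in a Riemannian manifold with $\sec\ge\kappa$ has curvature $\ge\kappa$ in its length metric [AKP].
* Suppose compact Alexandrov spaces converge without collapse, and extremal subsets of them, such as their boundaries, converge as subsets. Then these subsets also converge in the Gromov–Hausdorff sense with their induced length metrics [P1, Theorem 1.2].

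By (F5), $X$ has no boundary. Fix $p\in\partial K$, and let $\phi\le-d_p^2$ be given by Theorem 2 with $h=-|v|^2$. For small $\tau>0$, the set $\{\phi\ge-\tau^2\}$ is a compact neighborhood of $p$ inside $\overline B(p,\tau)$. It contains all shortest paths between its points. So
$$K'=K\cap\{\phi\ge-\tau^2\}$$
is a convex body that agrees with $K$ near $p$, and Corollary 4 applies to it.

We obtain convex bodies $K_i\to K'$ in the approximating manifolds, with $\partial K_i\to\partial K'$. Each $K_i$ is a compact superlevel set of a strictly concave function. It is therefore a contractible manifold with boundary, so $\partial K_i$ is connected. By the two quoted theorems, $\partial K'$ has curvature $\ge\kappa$ in its length metric.

The length metric of the boundary of an Alexandrov space induces the usual topology [PP1], and the length metrics of $\partial K$ and $\partial K'$ agree near $p$. So each component of $\partial K$ is a complete length space that locally has curvature $\ge\kappa$. The globalization theorem finishes the proof. ∎

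## 8. Sharpness

Since $\lambda$-concavity is local, it also holds along geodesics that are not minimizing.

**Noncollapsing is necessary for every $\lambda$.** The surfaces $\mathbb R\times S^1$ with metrics $dt^2+i^{-2}e^{2t}d\vartheta^2$ have curvature $-1$ and collapse to $\mathbb R$. Along a unit-speed geodesic tangent to $\{t=0\}$, we have $t(\tau)=\log\cosh\tau$.

The function $f(t)=Mt+\lambda t^2/2$ is $\lambda$-concave for every $M$. If it has $\mu$-concave lifts near $0$, then $f(\log\cosh\tau)$ is $\mu$-concave near $0$. This forces $\mu\ge M$, and $M$ is arbitrary.

**Concave functions need not have exactly concave lifts.** The metrics $dt^2+(1+i^{-1}\cos t)^2d\vartheta^2$, $i\geq2$, have curvature $\ge-1$ and converge to the flat cylinder, on which $f=t$ is concave.

By Clairaut's relation, a geodesic tangent to $\{t=1\}$ oscillates forever between $t=1$ and $t=-1$. A concave function defined near $\{|t|\le1\}$ is bounded along this complete geodesic, hence constant along it. So it cannot be close to $f$.

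**Large convex bodies need not lift.** In the same example, suppose convex bodies $K_i$ converge to $K=\{|t|\le1\}$ with $\partial K_i\to\partial K$. For large $i$, the largest band $\{|t|\le t_0\}$ contained in $K_i$ has $1/2\le t_0\le2$.

A geodesic tangent to a parallel just outside this band enters the band after a short time in both directions. Such a short arc is the unique shortest path between its ends, so it lies in $K_i$. This contradicts the maximality of $t_0$.

**The points $p_i$ in Corollary 3 cannot be prescribed.** Let $X_i=X$ be a two-dimensional cone of total angle less than $\pi$ with vertex $p$, and let $p_i\to p$ with $p_i\ne p$. There are geodesic loops based at $p_i$ whose lengths tend to $0$. A 2-convex function with zero differential at $p_i$ would increase strictly along such a loop, which is impossible.
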